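\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\pol}{pol}
\newtheorem{THM}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assum}{Assumption}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}
\newtheorem{eg}[theorem]{Example}
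\numberwithin{equation}{section}

\begin{document}
\title[Global rigidity without property (T)]{Global rigidity of hyperbolic lattice actions\\ on arbitrary manifolds, without property (T)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a weakly irreducible higher rank lattice, such as $\SL_2(\Z[\sqrt{17}])$, acting smoothly on an arbitrary closed manifold with an induced weakly irreducible invariant measure. If the measure has full support and one element is Anosov, we prove that the action is smoothly conjugate to an affine action on an infranilmanifold. If the measure is a volume and one element is weakly hyperbolic, we prove that the action is smoothly conjugate to an affine action on a double coset space.

The main step is a microlocal argument that deduces smoothness of the stable and unstable bundles from dynamical cocycle super-rigidity and Zariski density alone.
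\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $G$ be a connected semisimple real algebraic Lie group with no compact factors, and let $\Gamma<G$ be a lattice. Throughout, $D$ denotes $G$ or $\Gamma$, $M$ is a closed connected manifold of dimension $n\ge1$, and all actions are $C^\infty$.

We use the terminology of Lee \cite{Lee}. The lattice is \emph{weakly irreducible} if it is virtually a product of irreducible lattices in groups of real rank at least two. The basic example without property (T) is $\SL_2(\Z[\sqrt{17}])<\SL_2(\R)\times\SL_2(\R)$. For such lattices Lee proved a dynamical cocycle super-rigidity theorem. He deduced rigidity of hyperbolic actions that are either close to an affine action or given on a nilmanifold.

Behind these results lies a central question of the Zimmer program \cite{Fisher}: does hyperbolicity force both the manifold and the action to be algebraic? We answer it under Lee's irreducibility hypothesis, with no assumption on the topology or dimension of $M$.

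\subsection{Main rigidity results}

A probability preserving $G$-action is \emph{weakly irreducible} if, for each rank one simple factor, the product of the other factors acts ergodically. A $\Gamma$-action is \emph{induced weakly irreducible} if its suspension has this property.

\begin{assum}\label{A}
The group $D$ preserves a Borel probability measure $\mu$ on $M$, and one of the following holds.
\begin{enumerate}
\item[(a)] $G$ has property (T).
\item[(b)] $G$ has real rank at least two. If $D=G$, the action on $(M,\mu)$ is weakly irreducible. If $D=\Gamma$, then $\Gamma$ is weakly irreducible and the action is induced weakly irreducible.
\end{enumerate}
\end{assum}

\subsubsection*{Weakly hyperbolic actions}
Margulis and Qian \cite{MQ} call an action weakly hyperbolic if the stable bundles of finitely many partially hyperbolic elements span $TM$. We use a version of this condition that concerns one element.

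\begin{defn}\label{def:wh}
An element $g_0\in D$ is \emph{weakly hyperbolic} if it acts as a partially hyperbolic diffeomorphism, with splitting $E^s\oplus E^c\oplus E^u$, and
\[
\sum_{\gamma\in D}\gamma_*E^s=TM=\sum_{\gamma\in D}\gamma_*E^u .
\]
\end{defn}

No bunching or integrability of $E^c$ is required. For the weakly hyperbolic affine actions of \cite{MQ,Lee}, every $\R$-regular element is weakly hyperbolic, and being a weakly hyperbolic element is a $C^1$-open condition.

Let $H$ be a Lie group with finitely many components, $K$ a compact subgroup, and $\Lambda$ a cocompact lattice acting freely on $H/K$. A diffeomorphism of $\Lambda\backslash H/K$ is \emph{affine} if it is induced by $h\mapsto b\,\varphi(h)$, where $b\in H$, $\varphi\in\Aut(H)$ and $\varphi(K)=K$.

\begin{THM}[Global rigidity, weakly hyperbolic case]\label{thm:wh}
Let $D$ act on $M$, and suppose that Assumption \ref{A} holds for a smooth positive volume $\mu$. If some element is weakly hyperbolic, then the action is $C^\infty$ conjugate to an affine action on a manifold $\Lambda\backslash H/K$ as above.
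\end{THM}

The irreducibility of the action in (b) cannot be omitted; see Example \ref{eg}.

\subsubsection*{Anosov actions}
For an Anosov element, no invariant volume is needed.

\begin{THM}[Global rigidity, Anosov case]\label{thm:anosov}
Let $\Gamma$ act on $M$, and suppose that Assumption \ref{A} holds for a fully supported measure $\mu$. If some element acts as an Anosov diffeomorphism, then the action is $C^\infty$ conjugate to an affine action on an infranilmanifold.
\end{THM}

\begin{rmk} The closest earlier results are the following.
\begin{enumerate}
\item Lee \cite{Lee} obtains the conclusion of Theorem \ref{thm:anosov} when $M$ is already a nilmanifold and the action lifts to its universal cover. His theorem on weakly hyperbolic actions, like that of \cite{MQ}, is local.
\item Lee and Maldonado \cite{LM} recently classified volume preserving Anosov actions of lattices in \emph{simple} higher rank groups on arbitrary manifolds, even in finite regularity. Their proof uses the compact error term in Zimmer's theorem and a higher rank abelian subgroup with many Anosov elements. Neither is available to us at the outset.
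\item Damjanovi\'c, Spatzier, Vinhage and Xu \cite{DSVX} obtain double coset models for volume preserving accessible actions of $G$. They assume that every simple factor has rank at least two, and that a dense subset of a split Cartan subgroup is partially hyperbolic.
\end{enumerate}
\end{rmk}

Earlier classification theorems, under restrictions on the dimension or the weights, are due to Feres and Labourie \cite{FL} and to Goetze and Spatzier \cite{GS}. When there are no rank one factors, Brown, Rodriguez Hertz and Wang \cite{BRHW} treat Anosov actions on nilmanifolds without an invariant measure. For the same groups, Rodriguez Hertz and Wang \cite{RHW} show that real-analytic actions preserving an ergodic volume are affine on an open dense set.

\begin{rmk}
We do not treat weakly hyperbolic actions in the sense of \cite{MQ} unless they have an element as in Definition \ref{def:wh}. Also, case (a) allows the factors $\Sp(m,1)$ and $F_4^{-20}$. For these factors, and only for them, case (a) rests on the cocycle super-rigidity theorem of Fisher and Hitchman \cite{FH}, which was published as an announcement with the proof outlined.
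\end{rmk}

\subsection{Smoothness from dynamical super-rigidity}

The main ingredient does not involve lattices or rank. Write $\pol(g)$ for the polar (hyperbolic) part of $g$ in its Jordan decomposition. Let $\Delta<G$ be a countable Zariski dense subgroup acting on $M$.

\begin{defn}
A point $x\in M$ is \emph{super-rigid} if there is a continuous representation $\rho_x:G\to\GL(T_xM)$ such that
\[
\lim_{j\to\pm\infty}\frac1j\log\|d\gamma^jv\|=\lambda
\]
whenever $\gamma\in\Delta$, $v\neq0$ and $\rho_x(\pol\gamma)v=e^\lambda v$.
\end{defn}

\begin{THM}\label{thm:smooth}
Suppose that the super-rigid points are dense in $M$, and that $g_0\in\Delta$ is weakly hyperbolic for the action of $\Delta$. Then $E^s$, $E^c$ and $E^u$ are $C^\infty$, and $\Delta$ preserves a $C^\infty$ affine connection.
\end{THM}

Here is the idea. The translates of the stable and unstable projections generate a finite dimensional algebra. This algebra appears in \cite{LM}, which builds on \cite{KLZ}. A stable bundle can be singular only at covectors that annihilate it. A given covector annihilates only a Zariski thin set of translates, and the other translates already determine the whole algebra. Thus no covector can be singular. The dependence on the translates is nonlinear, so this reasoning has to be run as a bootstrap of H\"older exponents.

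\subsection{Outline of the paper}

Section \ref{sec:pre} states the results we quote. Section \ref{sec:micro} contains the regularity criterion, and Section \ref{sec:alg} proves Theorem \ref{thm:smooth}.

Theorem \ref{thm:wh} is proved in Section \ref{sec:wh}. There we first show that the whole field $x\mapsto\rho_x$ is smooth. We then use a spectral gap, in place of property (T), to show that the amenable error term in Lee's theorem is compact. Theorem \ref{thm:anosov} is proved in Section \ref{sec:anosov}, which is independent of Section \ref{sec:wh}. Section \ref{sec:other} gives two further consequences and an example.

\section{Preliminaries}\label{sec:pre}

\subsection{Algebraic groups}
After passing to a finite central cover, we assume that $G$ is the group of real points of a simply connected semisimple group. Its continuous finite dimensional representations are then rational, and there are finitely many isomorphism classes in each dimension. We use the same letter for a representation of $G$ and of its Lie algebra $\mathfrak g$.

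The polar parts of the elements of $\Delta$ generate a Zariski dense subgroup. Indeed, its Zariski closure is normal, and $\Delta$ contains $\R$-regular elements \cite{BL,Benoist}.

For Theorems \ref{thm:wh} and \ref{thm:anosov} we take $\Delta=\Gamma$ if $D=\Gamma$. If $D=G$, we take a countable dense subgroup containing $g_0$. In that case the spanning condition passes from $G$ to $\Delta$, and invariance of continuous objects passes from $\Delta$ to $G$.

\subsection{Dynamical super-rigidity}

\begin{lem}\label{lem:sr}
Let $x$ be super-rigid.
\begin{enumerate}
\item The representation $\rho_x$ is unique. For $\gamma\in\Delta$, the point $\gamma x$ is super-rigid and
\begin{equation}\label{eq:equiv}
d\gamma\,\rho_x(g)\,d\gamma^{-1}=\rho_{\gamma x}(\gamma g\gamma^{-1}).
\end{equation}
\item If $S$ is a continuous $\Delta$-invariant tensor field of type $(1,k)$, then $\rho_x(G)$ fixes $S(x)$.
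\item If $h\in\Delta$ is partially hyperbolic, then $E^s_h(x)$, $E^c_h(x)$, $E^u_h(x)$ are sums of eigenspaces of $\rho_x(\pol h)$, taken in increasing order of the eigenvalues.
\end{enumerate}
\end{lem}

\begin{proof}
The forward exponent of a vector is the largest exponent among its components in the eigenspaces of $\rho_x(\pol\gamma)$, and the backward exponent is the smallest. So the dynamics determines each $\rho_x(\pol\gamma)$, and (1) follows.

If $v_i$ has exponent $\lambda_i$, then $\|d\gamma^jS(v_1,\dots,v_k)\|\le C\prod_i\|d\gamma^jv_i\|$ for all $j\in\Z$. Hence $S(v_1,\dots,v_k)$ lies in the eigenspace with exponent $\sum\lambda_i$. Thus every $\rho_x(\pol\gamma)$ fixes $S(x)$, which gives (2).

By domination, $E^s_h$ and $E^s_h\oplus E^c_h$ belong to the forward filtration, while $E^u_h$ and $E^c_h\oplus E^u_h$ belong to the backward filtration. This gives (3).
\end{proof}

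\begin{theorem}[Cocycle super-rigidity]\label{thm:csr}
Suppose that Assumption \ref{A} holds and $\mu$ is ergodic. On a finite extension of $(M,\mu)$ there is a measurable frame in which $d_x\gamma=\pi(\gamma)\mathcal E(\gamma,x)$. Here $\pi$ is a representation of $G$, and $\mathcal E$ takes values in an amenable algebraic group commuting with $\pi(G)$. In this frame, the Lyapunov exponents and subspaces of each $\gamma$ are those of $\pi(\gamma)$.
\end{theorem}

In case (b) this is Lee's dynamical cocycle super-rigidity theorem \cite[\S4]{Lee}. In case (a) the group containing $\mathcal E$ is compact; see \cite{Zimmer}, \cite[Theorems 1.4, 1.5]{FM} and \cite{FH}. We use two consequences.
\begin{enumerate}
\item[(S1)] Under Assumption \ref{A}, almost every point is super-rigid. If $\mu$ is not ergodic, apply the theorem to its ergodic components.
\item[(S2)] If $\mu$ is ergodic, then $x\mapsto\rho_x$ is measurable and $\rho_x\simeq\pi$ almost everywhere. The cocycle $c(\gamma,x)=d_x\gamma\circ\rho_x(\gamma)^{-1}$ preserves a measurable family of probability measures on the full flag manifolds of the spaces $T_xM$.
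\end{enumerate}
For the last assertion, take a measure fixed by the amenable group and average over the fibers of the finite extension.

\subsection{Partially hyperbolic diffeomorphisms}\label{sec:ph}
A diffeomorphism $f$ is \emph{partially hyperbolic} if it preserves a continuous splitting $E^s\oplus E^c\oplus E^u$, with $E^c$ possibly zero, such that for some $N$ and all unit vectors $v^*\in E^*(x)$,
\[
\|df^Nv^s\|<\|df^Nv^c\|<\|df^Nv^u\|,\qquad \|df^Nv^s\|<1<\|df^Nv^u\|.
\]
We recall some standard facts \cite{HPS,Pesin}. The three bundles are H\"older continuous. The bundle $E^s$ is tangent to a foliation $W^s$ with uniformly $C^\infty$ leaves. Call a continuous function \emph{smooth along $W^s$} if its leafwise derivatives of every order are locally bounded on $M$.

Both $E^s$ and $E^{cs}=E^s\oplus E^c$ are smooth along $W^s$. For $E^{cs}$ this is the $C^r$ section theorem, which applies for every $r$ because $df^{-1}$ contracts the Grassmannian near $E^{cs}$ and $f$ contracts the leaves.

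The foliation $W^s$ is absolutely continuous. The conditional density of volume on the plaque of $x$ is proportional to
\[
y\mapsto\prod_{j\ge0}\frac{J(f^jx)}{J(f^jy)},\qquad J=\frac{|\det df|}{|\det df|_{E^s}|},
\]
so its leafwise derivatives of every order are uniformly bounded. The same statements hold for $W^u$, $E^u$ and $E^{cu}=E^c\oplus E^u$.

\begin{theorem}[Invariance principle; \cite{Ledrappier}, {\cite[\S4]{ASV}}]\label{thm:ip}
Let $f$ be partially hyperbolic and preserve a volume $\mu$. Consider a smooth extension of $f$ to a bundle with compact fibers, with continuous invariant holonomies along $W^s$. Let $\int m_x\,d\mu(x)$ be an invariant probability measure whose fiberwise Lyapunov exponents vanish. Then on a set of full measure, holonomy carries $m_x$ to $m_y$ whenever $y\in W^s(x)$.
\end{theorem}

\subsection{Unitary representations and $1$-cocycles}\label{sec:shalom}
Assume case (b). Put $D'=G$ if $D=G$. If $D=\Gamma$, let $D'$ be a normal subgroup of finite index that is a product of irreducible higher rank lattices. Given a unitary or orthogonal representation $\cH$ of $D$ and a rank one factor $G_i$, let $\cH_i$ be the largest subspace on which $D'$ acts through a continuous representation of $G_i$.

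\begin{theorem}[Shalom]\label{thm:shalom}
If $G_i$ acts trivially on $\cH_i$ for every rank one factor $G_i$, then the reduced cohomology $\overline{H^1}(D,\cH)$ vanishes.
\end{theorem}

Indeed, by \cite[Theorems 3.1, 4.1]{Shalom}, applied as in \cite[\S3]{Lee}, every cocycle of $D'$ is almost cohomologous to a sum of cocycles of the simple factors and a homomorphism into the invariant vectors. Higher rank factors have property (T), and homomorphisms from $D'$ to a vector space vanish. Finally, restriction to $D'$ is injective on reduced cohomology.

\section{A microlocal regularity criterion}\label{sec:micro}

Recall that $(x,\eta)\notin\WF(u)$ if, for some smooth cutoff $\chi$ with $\chi(x)\ne0$, the Fourier transform of $\chi u$ decays rapidly on a conic neighborhood of $\eta$. The first lemma is known; see \cite{RT,FKS} and, for Anosov bundles, \cite{GP}.

\begin{lem}\label{lem:wf}
If $u$ is smooth along $W^s$ and $\eta|_{E^s(x)}\ne0$, then $(x,\eta)\notin\WF(u)$.
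\end{lem}

\begin{proof}
Take $\chi$ supported in a small foliation box at $x$. For $\xi$ in a narrow cone around $\eta$, the gradient of $y\mapsto\xi\cdot y$ along each plaque has length at least a constant times $|\xi|$. Disintegrate $\int e^{-i\xi\cdot y}\chi u\,dy$ along the plaques and integrate by parts on each. The plaques, the densities and $u$ have uniformly bounded derivatives, so the integral is $O(|\xi|^{-N})$ for every $N$.
\end{proof}

The next proof is an elementary form of Bony's paralinearization \cite{Bony}.

\begin{prop}\label{prop:boot}
Let $U\subset\R^n$ be open and let $u:U\to\R^m$ be locally H\"older continuous. Suppose that for each $x\in U$ and $\eta\ne0$ there are smooth maps $A:\R^m\to\R^l$ and $B:\R^l\to\R^m$ such that
\[
u=B(A(u))\ \text{ near }x,\qquad (x,\eta)\notin\WF(A(u)).
\]
Then $u$ is $C^\infty$.
\end{prop}

\begin{proof}
Suppose that $u\in C^{k+\sigma}_{\rm loc}$, with $k\geq0$ an integer and $\sigma\in(0,1)$ irrational. It suffices to show that $u\in C^{k+2\sigma}_{\rm loc}$, since iteration then makes $k$ arbitrarily large.

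Fix $x$. By compactness of the sphere, there are finitely many pairs $(A_a,B_a)$, open cones $C_a$ covering $\R^n\setminus\{0\}$, and a cutoff $\chi$ equal to $1$ near $x$, such that the Fourier transform of $w_a=\chi A_a(u)$ decays rapidly on $C_a$. Take a cutoff $\chi'$, equal to $1$ near $x$, on whose support $u=B_a(w_a)$ for all $a$.

Let $v=\partial^\beta(\chi'u)$ with $|\beta|=k$. Then $v(y)=\Phi_a(y,J_a(y))$, where $\Phi_a$ is smooth and $J_a\in C^\sigma(\R^n)$ is the $k$-jet of $w_a$. Taylor's formula for $\Phi_a$ gives
\[
v(y)=v(z)+\ell_z(y-z)+\ell'_z\big(J_a(y)-J_a(z)\big)+O\big(|y-z|^2+|y-z|^{2\sigma}\big),
\]
with uniformly bounded linear maps $\ell_z,\ell_z'$.

Let $\widehat\psi\in C_c^\infty(C_a)$ and $\psi_j(y)=2^{jn}\psi(2^jy)$. Convolution with $\psi_j$ kills polynomials, and $\|\psi_j*J_a\|_\infty=O(2^{-jN})$ for every $N$. Integrating the expansion against $\psi_j(z-y)$ therefore gives
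\[
\|\psi_j*v\|_\infty=O(2^{-2\sigma j}).
\]
A Littlewood--Paley kernel is a finite sum of such kernels $\psi$. Hence $v\in C^{2\sigma}$.
\end{proof}

\section{Smoothness of the invariant splitting}\label{sec:alg}

In this section the super-rigid points are dense and $g_0\in\Delta$ is partially hyperbolic. Let $P^s$ be the projection onto $E^s$ along $E^{cu}$, and $P^u$ the projection onto $E^u$ along $E^{cs}$. For $*=s,u$, let $\cS^*$ be the real span of the fields $\gamma_*P^*$, $\gamma\in\Delta$. Let $\cA$ be the unital real algebra generated by $\cS^s+\cS^u$. It consists of H\"older sections of $\End(TM)$.

\subsection{The algebra of projections}

\begin{prop}\label{prop:alg}
\begin{enumerate}
\item The algebra $\cA$ is finite dimensional and semisimple. The action of $\Delta$ extends to a rational action of $G$ by automorphisms, preserving $\cS^s$ and $\cS^u$. At super-rigid points, $(g\cdot a)(x)=\rho_x(g)a(x)\rho_x(g)^{-1}$.
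\item The $\cA$-modules $T_xM$, $x\in M$, are all isomorphic.
\item If $g_0$ is weakly hyperbolic, then $\cA$ has no nonzero commutative quotient.
\item If $E^c(x)\subset\cS^sT_xM\cap\cS^uT_xM$ at some super-rigid point, then $g_0$ is weakly hyperbolic. In particular, Anosov elements are weakly hyperbolic.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Let $\pi_1,\dots,\pi_r$ represent the isomorphism classes of the $\rho_x$, and put $\varpi=\bigoplus\pi_i$. Lemma \ref{lem:sr}(3) gives spectral projections $p_i^*$ of $\pi_i(\pol g_0)$ with the following property: any isomorphism $\rho_x\simeq\pi_i$ carries $(\gamma_*P^*)(x)$ to $\pi_i(\gamma)p_i^*\pi_i(\gamma)^{-1}$ for all $\gamma\in\Delta$. Put $p^*=\bigoplus p_i^*$.

A continuous section vanishes if it vanishes at all super-rigid points. So $\cA$ is isomorphic to the matrix algebra generated by the $\varpi(\Delta)$-conjugates of $p^s$ and $p^u$. By Zariski density, the span of the conjugates of $p^*$ is $G$-invariant. This defines the action of $G$.

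Choose a Cartan involution $\theta$ that inverts $\pol g_0$, and inner products with $\pi_i(g)^t=\pi_i(\theta g)^{-1}$. Then $p^*$ is symmetric, so the matrix algebra is closed under transposition. It is therefore semisimple.

(2) A module is determined by the traces of the central idempotents of $\cA$. These are continuous integer valued functions of $x$, hence constant. In particular, every $T_xM$ is faithful.

(3) Otherwise some simple factor $e\cA$, with $e$ a central idempotent, is a field. The connected group $G$ fixes $e$ and acts trivially on this field. So $e\,\gamma_*P^s$ is an idempotent of the field that does not depend on $\gamma$. It is nonzero because $\cS^sT_xM=T_xM$. Hence $eP^s=e$, and likewise $eP^u=e$. This contradicts $P^sP^u=0$.

(4) The subspace $\cS^sT_xM$ is $\rho_x(G)$-invariant and contains $E^{cs}(x)$. On the quotient, $\rho_x(\pol g_0)$ has determinant one and all its eigenvalues exceed one. So the quotient is zero. By (2) it is zero at every point. The same argument applies to $\cS^u$.
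\end{proof}

\begin{prop}\label{prop:smooth}
If $g_0$ is weakly hyperbolic, then every element of $\cA$ is $C^\infty$.
\end{prop}

\begin{proof}
In a chart, let $u$ be the tuple of matrix functions given by a basis of $\cS=\cS^s+\cS^u$. Fix $(x,\eta)$ with $\eta\neq0$. For $*=s,u$, the set
\[
O^*=\{g\in G:\eta\circ(g\cdot P^*)(x)\ne0\}
\]
is Zariski open, and it is nonempty by weak hyperbolicity. Thus $\Delta\cap O^s\cap O^u$ is Zariski dense. It therefore contains elements $\gamma_1,\dots,\gamma_k$ such that the fields $\gamma_{i*}P^s$ and $\gamma_{i*}P^u$ span $\cS$.

Let $w$ be the tuple of orthogonal projections onto the bundles
\[
\gamma_{i*}E^s,\quad\gamma_{i*}E^{cs},\quad\gamma_{i*}E^u,\quad\gamma_{i*}E^{cu}\qquad(1\le i\le k).
\]
The first two are smooth along $\gamma_iW^s$ and the last two along $\gamma_iW^u$. The covector $\eta$ annihilates none of these foliations at $x$. By Lemma \ref{lem:wf}, $(x,\eta)\notin\WF(w)$.

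These bundles are the images and kernels of idempotents that are constant linear combinations of the entries of $u$. So $w$ is a smooth function of $u$ near $x$. Conversely, an idempotent is a smooth function of its image and kernel, and our idempotents span $\cS$. So $u$ is a smooth function of $w$ near $x$. Proposition \ref{prop:boot} now applies.
\end{proof}

\subsection{The invariant connection}

\begin{lem}\label{lem:conn}
Let $\cB$ be a finite dimensional semisimple unital algebra of smooth sections of $\End(TM)$, with no nonzero commutative quotient. There is a smooth connection that makes every element of $\cB$ parallel and is preserved by every diffeomorphism normalizing $\cB$.
\end{lem}

\begin{proof}
As above, all the modules $T_xM$ are isomorphic to one module $V$. The module isomorphisms $V\to T_xM$ form a smooth principal bundle. Hence the connections making $\cB$ parallel form a nonempty affine space over the $1$-forms with values in the commutant $\cB'$. Adding such a form changes the torsion by its image under the alternation map
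\[
\partial:V^*\otimes\cB'\to\textstyle\bigwedge^2V^*\otimes V .
\]

This map is injective. An element $q$ of its kernel is symmetric, and so is $\cB$-linear in both variables. Thus $ab\,q(v,w)=q(av,bw)=ba\,q(v,w)$ for $a,b\in\cB$. The values of $q$ span a submodule on which $\cB$ acts commutatively, so $q=0$.

Choose an inner product on $V$ for which $\cB$ is closed under transposition. The normalizer of $\cB$ in $\GL(V)$ is then closed under transposition as well. It preserves $\operatorname{im}\partial$, and hence also $(\operatorname{im}\partial)^\perp$. This complement defines a subbundle of $\bigwedge^2T^*M\otimes TM$ that is invariant under all diffeomorphisms normalizing $\cB$. Exactly one of our connections has its torsion in this subbundle.
\end{proof}

Theorem \ref{thm:smooth} follows from Propositions \ref{prop:alg} and \ref{prop:smooth} and from Lemma \ref{lem:conn} with $\cB=\cA$.

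\section{Global rigidity of weakly hyperbolic actions}\label{sec:wh}

We assume the hypotheses of Theorem \ref{thm:wh}. By (S1) and Section \ref{sec:alg}, the algebra $\cA$ is smooth and parallel for an invariant connection $\nabla$. The letter $h$ will denote a $\Delta$-conjugate of $g_0$. The foliations $W_h^s$ are smooth and span $TM$, so the Hopf argument shows that $\mu$ is ergodic. Thus (S2) applies.

\subsection{Smoothness of the super-rigidity representation}

The algebra $\cA$ need not determine $\rho_x$. For example, if $\pi=\pi_1\otimes\pi_2$ is a representation of $G_1\times G_2$, the splitting of $g_0$ may involve $\pi_1$ only. A second regularity argument is therefore needed.

\begin{prop}\label{prop:rho}
The field $x\mapsto\rho_x$ agrees almost everywhere with a smooth field of representations.
\end{prop}

The proof combines velocity averaging \cite{GLPS} with the blow-up method of partial regularity theory \cite{Giaquinta}.

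\begin{proof}
\textbf{Step 1: Transport equations.}
Write $\pol g_0=\exp a$, with $a$ in a split Cartan subalgebra $\mathfrak a$. Choose a regular $a'\in\mathfrak a$ with the following properties.
\begin{itemize}
\item We have $g_1\exp(a')g_1^{-1}=\pol\gamma_1$ for some $g_1\in G$ and $\gamma_1\in\Delta$.
\item The closed Weyl chamber of $a'$ contains $a$.
\item Every weight of $\pi$ that is nonzero on $a$ has the same sign on $a'$.
\end{itemize}
The last two hold when the direction of $a'$ is close to that of $a$. Directions with the first property are dense; for lattices this follows from \cite{PR}. Let $Q^s,Q^u$ be the minimal parabolic subgroups given by the roots that are negative, respectively positive, on $a'$.

For a representation $\tau\simeq\pi$ and $g\in G$, sum the eigenspaces of $\tau(\Ad(g)a')$ in increasing order to get a flag $F_g^s(\tau)$, and in decreasing order to get a flag $F_g^u(\tau)$. Let $V_g^*$ be the image of $g\cdot P^*\in\cA$. It is a smooth parallel subbundle of $TM$. Both $F_g^*$ and $V_g^*$ depend only on $gQ^*$.

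Work in a chart. Let $\cR$ be the manifold of representations of $\mathfrak g$ on $\R^n$ isomorphic to $\pi$. Let $w_g^*(\tau)\in\R^m$ be the tuple of orthogonal projections onto the members of $F_g^*(\tau)$. We claim that for every smooth vector field $Y$ tangent to $V_g^*$, the function $w(x)=w_g^*(\rho_x)$ satisfies
\begin{equation}\label{eq:transport}
Yw=\Theta(x,w)Y
\end{equation}
in the sense of distributions. Here $\Theta$ is the smooth function for which \eqref{eq:transport} is the equation of parallel transport of flags.

Take $*=s$, and first let $g=\delta g_1$ with $\delta\in\Delta$. Put $\gamma=\delta\gamma_1\delta^{-1}$. For almost every $x$, the flag $F_g^s(\rho_x)$ is the forward Lyapunov filtration of $\gamma$, and $d\gamma^jv\to0$ for all $v\in V_g^s(x)$. The maps $\gamma^j$ commute with parallel transport and shrink the geodesic segment with initial vector $v$. So parallel transport along this segment preserves forward exponents.

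By Fubini's theorem, $w$ therefore solves the parallel transport equation along almost every orbit of the local geodesic flow on the total space of $V_g^s$. The resulting distributional equation is linear in $v$, and this gives \eqref{eq:transport}. Since $\Delta$ acts minimally on $G/Q^s$ \cite[\S8]{Mostow}, the equation extends to all $g$ by bounded convergence. The case $*=u$ is symmetric.

Let $K_G$ be a maximal compact subgroup of $G$. It is connected and transitive on each $G/Q^*$. Give $I=K_G\times\{s,u\}$ its invariant probability measure. For $\iota=(k,*)$, write $w_\iota=w_k^*$, $V_\iota=V_k^*$ and $Y_{\iota,i}=(k\cdot P^*)\partial_i$. Two properties will be used.
\begin{enumerate}
\item[(W1)] For every $x$ and $\eta\ne0$, we have $\eta|_{V_\iota(x)}\ne0$ for almost every $\iota$.
\item[(W2)] Every conull subset of $I$ contains a finite set $J$ such that $\tau\in\cR$ is a smooth function of $(w_\iota(\tau))_{\iota\in J}$.
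\end{enumerate}
Property (W1) follows from weak hyperbolicity and analyticity in $k$. For (W2), note that for almost every $g$, both $gQ^s$ and $gQ^u$ are represented in the given conull set. The opposite flags $F_g^s(\tau)$ and $F_g^u(\tau)$ determine $\tau(\Ad(g)a')$ smoothly, and finitely many of these vectors $\Ad(g)a'$ span $\mathfrak g$.

\medskip
\textbf{Step 2: Finitely many averages control $\rho$.}
Define $W:\cR\to L^2(I,\R^m)$ by $W(\tau)=(w_\iota(\tau))_\iota$. By (W2), $W$ is an immersion. Moreover, $\|W\|$ is constant, so weak convergence $W(\tau_j)\rightharpoonup W(\tau_0)$ implies strong convergence. Passing to subsequences that converge almost everywhere and using (W2), we see that it also implies $\tau_j\to\tau_0$.

Fix $\tau_0\in\cR$. There are a finite rank orthogonal projection $\Pi$ of $L^2(I,\R^m)$ and a constant $C$ such that
\begin{equation}\label{eq:moments}
\|W(\tau)-W(\tau')\|\le C\|\Pi W(\tau)-\Pi W(\tau')\|
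\end{equation}
for \emph{all} $\tau\in\cR$ and all $\tau'$ near $\tau_0$. To see this, first choose $\Pi$ injective on the image of $d_{\tau_0}W$. This gives \eqref{eq:moments} when $\tau$ and $\tau'$ both lie in a neighborhood $\mathcal N$ of $\tau_0$. By the statement on weak convergence, we can enlarge $\Pi$ so that $\Pi W(\cR\setminus\mathcal N)$ stays away from $\Pi W(\tau_0)$. Since $W$ is bounded, this gives the remaining case.

\medskip
\textbf{Step 3: Smoothness on an open set of full measure.}
Let $x_0$ be a point of approximate continuity of $\rho$, and put $\tau_0=\rho_{x_0}$. Fix a chart of $\cR$ near $\tau_0$, and define
\[
e(z,r,\tau)=\Big(\frac1{|B(z,r)|}\int_{B(z,r)}\|W(\rho_y)-W(\tau)\|^2dy\Big)^{1/2}+r^{1/2}.
\]

\emph{Claim.} There are $\kappa\in(0,1/4)$ and $\varepsilon,C_0>0$ with the following property. If $|z-x_0|$, $|\tau-\tau_0|$ and $e=e(z,r,\tau)$ are less than $\varepsilon$, then some $\tau'$ satisfies $|\tau'-\tau|\le C_0e$ and $e(z,\kappa r,\tau')\le e/2$.

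Put $Y_{\iota,i}^0=Y_{\iota,i}(x_0)$. Consider the constant coefficient system
\begin{equation}\label{eq:linear}
Y_{\iota,i}^0\big(d_{\tau_0}w_\iota(\zeta)\big)=0\qquad(\iota\in I,\ 1\le i\le n)
\end{equation}
for a function $\zeta:B(0,1/2)\to T_{\tau_0}\cR$. By (W1) and (W2), its symbol is injective at every $\eta\neq0$. So a finite subsystem is elliptic. Hence there is $C_0$ such that every solution with $\|d_{\tau_0}W(\zeta)\|^2_{L^2}\le|B(0,1)|$ satisfies $|\zeta|+|d\zeta|\le C_0$ on $B(0,1/4)$. Choose $\kappa$ with
\[
\|d_{\tau_0}W\|\,C_0\kappa+\kappa^{1/2}<1/2 .
\]

Suppose that the claim fails for these constants. We get counterexamples $(z_j,r_j,\tau_j)$ with $z_j\to x_0$, $\tau_j\to\tau_0$ and $e_j\to0$. The functions
\[
f_j(y)=e_j^{-1}\big(W(\rho_{z_j+r_jy})-W(\tau_j)\big)
\]
have mean square at most one on $B(0,1)\times I$. By \eqref{eq:transport}, their derivatives along the fields $Y_{\iota,i}(z_j+r_jy)$ are $O(r_j/e_j)=O(r_j^{1/2})$. These fields converge to $Y_{\iota,i}^0$ in $C^1$, uniformly in $\iota$. Therefore
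\begin{equation}\label{eq:Hminus}
Y_{\iota,i}^0f_j\to0\quad\text{in }L^2\big(I;H^{-1}(B(0,1))\big).
\end{equation}

We show that $(\Pi f_j)$ is precompact in $L^2(B(0,1/2))$. Take $\chi\in C_c^\infty(B(0,1))$ equal to $1$ on $B(0,1/2)$, and take $\phi\in L^2(I,\R^m)$. For each frequency $\eta$, split the integral $\int_I\langle\widehat{\chi f_j}(\eta,\iota),\phi(\iota)\rangle\,d\iota$ into the parts over
\[
I_t(\eta)=\{\iota:\max_i|\eta(Y_{\iota,i}^0)|\le t|\eta|\}
\]
and over its complement. By Cauchy--Schwarz and \eqref{eq:Hminus}, the $L^2$ norm of this integral over $|\eta|\ge R\ge1$ is at most
\[
C\sup_\eta\|\phi\|_{L^2(I_t(\eta))}+Ct^{-1}\big(o(1)+R^{-1}\big)\qquad(j\to\infty).
\]
The first term tends to zero with $t$, by (W1) and compactness of the sphere. This proves precompactness.

After passing to a subsequence, $\Pi f_j$ converges almost everywhere on $B(0,1/2)$ and is dominated there by an $L^2$ function. By \eqref{eq:moments}, $\|f_j(y)\|$ is dominated as well. In particular, $\rho_{z_j+r_jy}\to\tau_0$ for almost every $y$. Since $\Pi W$ is an immersion at $\tau_0$, the quotient $(\rho_{z_j+r_jy}-\tau_j)/e_j$ converges almost everywhere, say to $\zeta(y)$. Dominated convergence gives $f_j\to d_{\tau_0}W(\zeta)$ in $L^2(B(0,1/2)\times I)$.

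By \eqref{eq:Hminus} and continuity in $\iota$, the function $\zeta$ solves \eqref{eq:linear}. For $\tau'_j=\tau_j+e_j\zeta(0)$ we obtain
\[
\limsup_j\, e(z_j,\kappa r_j,\tau_j')/e_j\le\|d_{\tau_0}W\|\,C_0\kappa+\kappa^{1/2}<1/2 .
\]
This contradiction proves the claim.

For a suitable small $r$, the quantity $e(z,r,\tau_0)$ is as small as we like for all $z$ near $x_0$. The claim can then be iterated at every such $z$, because the total change in $\tau$ is at most $2C_0e(z,r,\tau_0)$. By Campanato's criterion, $\rho$ has a H\"older version near $x_0$.

For this version, \eqref{eq:transport} shows that $Y^N(w_\iota\circ\rho)$ is locally bounded for all $N$ and all $Y$ tangent to $V_\iota$. So $\WF(w_\iota\circ\rho)$ annihilates $V_\iota$. By (W1), (W2) and Proposition \ref{prop:boot}, $\rho$ is smooth near $x_0$.

\medskip
\textbf{Step 4: Smoothness everywhere.}
Let $\Omega$ be the largest open set on which $\rho$ has a smooth version. It is invariant and has full measure. For $X\in\mathfrak g$, put $s_X(x)=\rho_x(X)$. By \eqref{eq:equiv}, $h_*s_X=s_{\Ad(h)X}$.

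Geodesics tangent to $E_h^s$ are complete, because $\exp_x(tv)=h^{-j}\exp(t\,dh^jv)$ and $dh^jv\to0$. As $E_h^s$ is parallel, the geodesic flow is a complete flow on its total space. Hence $\exp:E_h^s\to M$ is a submersion.

Let $x\in\Omega$ be recurrent for $h$, and let $v\in E_h^s(x)$. Then
\[
(\nabla^ks_X)(v,\dots,v)=dh^{-j}\circ(\nabla^ks_{\Ad(h^j)X})(dh^jv,\dots,dh^jv)\circ dh^j .
\]
If $k$ is large, independently of $x$, the right side tends to zero along the return times of $x$. By continuity, the left side vanishes for all $v\in E_h^s|_\Omega$. For recurrent $x\in\Omega$ the whole geodesic $\exp_x(tv)$ lies in $\Omega$. So $s_X(\exp_xv)$ is the parallel transport of
\[
\sum_{i<k}\frac1{i!}(\nabla^is_X)(v,\dots,v).
\]
This expression is smooth on all of $E_h^s|_\Omega$. Since $\exp$ is a submersion, $\rho$ has a smooth version near $\exp_xv$ for every $x\in\Omega$ and $v\in E_h^s(x)$.

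Thus $\Omega$ is invariant under moving along geodesics tangent to any $E_h^s$. Reversing the geodesics, so is its complement. These bundles span $TM$, so successive moves from any point cover an open set. The complement of $\Omega$ is null, and hence empty.
\end{proof}

Let $\cB$ be the unital algebra generated by the smooth fields $s_X$. It is isomorphic to the algebra generated by $\pi(\mathfrak g)$, so it is semisimple. It contains $\cA$, so it has no nonzero commutative quotient. \emph{From now on, $\nabla$ is the connection that Lemma \ref{lem:conn} associates with $\cB$.} It is $D$-invariant, and $\rho$ is parallel.

\begin{lem}\label{lem:parallel}
The torsion $T$ and curvature $R$ of $\nabla$ are parallel, and $R$ vanishes on $E_h^s\times E_h^s$.
\end{lem}

\begin{proof}
Let $S=T$ or $R$. By Lemma \ref{lem:sr}(2) and continuity, $\rho(G)$ fixes both $S$ and $\nabla S$. Since $\rho$ is parallel,
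\[
\nabla_vS=\rho(g)\nabla_vS=\nabla_{\rho(g)v}S .
\]
Weak hyperbolicity implies that $\pi$ has no trivial quotient, so $\nabla S=0$.

Next, $R(v,w)$ commutes with $\rho(G)$, and hence $R(v,w)=R(\rho(h^j)v,\rho(h^j)w)$. For $v,w\in E_h^s$ this tends to zero.
\end{proof}

\subsection{Vanishing of cohomology}

The next statement replaces property (T). Spectral gaps have been derived from the action on covectors in \cite{FS}, for tori, and in \cite{DD}.

\begin{prop}\label{prop:H1}
Let $E\to M$ be a smooth Euclidean vector bundle with a smooth isometric action of $D$ covering the given action. Then $H^1(D,L^2(E))=0$.
\end{prop}

\begin{proof}
In case (a) this follows from property (T). Assume (b), and put $\cH=L^2(E)$.

\textbf{Step 1: Spectral gap.}
Suppose that $(\phi_j)$ is an almost invariant sequence of unit vectors orthogonal to $\cH^D$. Then $\phi_j\rightharpoonup0$. A subsequence has a microlocal defect measure \cite{Gerard}. This is a probability measure $\nu$ on the cosphere bundle such that $\langle B\phi_j,\phi_j\rangle\to\int b\,d\nu$ for every pseudodifferential operator $B$ of order zero with scalar principal symbol $b$. Conjugation by $\gamma$ transforms principal symbols by the cotangent action. So almost invariance makes $\nu$ invariant.

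By domination, a covector direction that is recurrent for $h$ is supported on just one of $E_h^s$, $E_h^c$, $E_h^u$. By Poincar\'e recurrence, $\nu$-almost every covector is therefore a common eigenvector of the transposes of all the generators of $\cA$. This contradicts Proposition \ref{prop:alg}(3).

Thus $(\cH^D)^\perp$ has no almost invariant vectors. It follows that the coboundaries are closed, that is, $H^1(D,\cH)=\overline{H^1}(D,\cH)$.

\textbf{Step 2: Reduced cohomology.}
We verify the hypothesis of Theorem \ref{thm:shalom}. Let $G_i$ have rank one, and first let $D=\Gamma$. Put $\Phi=\Gamma/D'$. The space $\cH_i$ is $\Gamma$-invariant. Since $D'$ projects densely to $G_i$, the group $\Gamma$ acts on $\cH_i$ through a continuous representation of $G_i\times\Phi$. For $v,w\in\cH_i$, set
\[
q(v,w)(x)=\sum_{\varphi\in\Phi}\big\langle(\varphi v)(x),(\varphi w)(x)\big\rangle .
\]
Let $g_i$ denote the $G_i$-component of $g$. The function $(g,x)\mapsto q(g_i^{-1}v,g_i^{-1}w)(x)$ is invariant under $(g,x)\mapsto(g\gamma^{-1},\gamma x)$. It thus descends to the suspension, where it is invariant under the other factors of $G$. By weak irreducibility it is constant.

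By continuity in $g$, we get $q(v,w)(x)=|\Phi|\langle v,w\rangle_{\cH}$ almost everywhere. The Gram matrix of any finite family under $q(\cdot,\cdot)(x)$ has rank at most $|\Phi|\operatorname{rank}E$. So $\cH_i$ is finite dimensional, and the noncompact simple group $G_i$ acts trivially on it.

If $D=G$, the function $\langle v(x),w(x)\rangle$ is itself invariant under the other factors, and the same conclusion follows.
\end{proof}

\subsection{The invariant metric}

By \eqref{eq:equiv}, the maps $c(\gamma)=d\gamma\circ\rho(\gamma)^{-1}$ define a smooth action of $D$ on the bundle $TM$. This action preserves $\nabla$. Its Lyapunov exponents vanish almost everywhere, by the definition of super-rigid points.

\begin{prop}\label{prop:metric}
There is a $c$-invariant parallel Riemannian metric on $M$.
\end{prop}

\begin{proof}
Fix $o\in M$. Consider the linear maps of $T_oM$ obtained by applying some $c(\gamma)$ and then parallel transport along a path from $\gamma o$ to $o$. They form a group $\Sigma$. Let $L$ be its real Zariski closure. We must show that $L$ is compact.

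The frame bundle has a smooth, parallel, $c$-invariant reduction to $L$. In any associated bundle, the value at $o$ of a parallel invariant section is fixed by $\Sigma$. By Lemma \ref{lem:parallel}, parallel transport inside a leaf of $W_h^s$ does not depend on the path. It therefore defines invariant holonomies.

We use the following observation. Suppose that a measurable section of an associated bundle is invariant, on a conull set, under the holonomies of every $W_h^s$. Then it agrees almost everywhere with a parallel section. Indeed, choose a local frame of vector fields, each tangent to one of these foliations. Parallel transport along their successive flows, from a typical point, gives a smooth trivialization of the principal bundle. By Fubini's theorem, the section is almost everywhere constant in it. On vectors tangent to the foliations, the connection form then takes values in the Lie algebra of the stabilizer of this constant. By linearity it does so on all vectors.

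Apply Theorem \ref{thm:ip} and this observation to the family of measures in (S2). We find that $\Sigma$ fixes a probability measure on the full flag manifold of $T_oM$. The stabilizer of such a measure is an amenable algebraic group \cite[\S3.2]{Zimmer}. Hence $L$ is amenable.

Suppose that $L$ is not compact. Write $L=L_0\ltimes U$, with $L_0$ reductive and $U$ unipotent. If $L_0$ is noncompact, let $Z$ be its symmetric space, which is flat. Otherwise let $Z=U/[U,U]$, with an $L_0$-invariant inner product. In both cases $L$ acts transitively by isometries on a Euclidean space $Z$ of positive dimension, with algebraic point stabilizers.

The group $D$ acts by affine isometries on the $L^2$ sections of the associated $Z$-bundle. By Proposition \ref{prop:H1}, there is an invariant section $z$. For $y\in W_h^s(x)$, the distance between $z(y)$ and the parallel transport of $z(x)$ is unchanged when $(x,y)$ is replaced by $(h^jx,h^jy)$. For typical $x$ and $y$, both orbits visit a common Lusin set of $z$ with frequency greater than $1/2$. So this distance is zero.

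By the observation, $z$ is parallel. Then $\Sigma$, and hence $L$, fixes a point of $Z$. This contradicts transitivity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:wh}]
The connection $\nabla$ preserves a Riemannian metric on a closed manifold, so it is complete. Let $H$ be the group of diffeomorphisms of the universal cover $\widetilde M$ that preserve $\nabla$, the metric and every $s_X$. This is a closed subgroup of the isometry group, so its isotropy group $K$ is compact.

By Lemma \ref{lem:parallel} and \cite[Chapter VI, Theorem 7.8]{KN}, every linear isomorphism between tangent spaces of $\widetilde M$ that preserves $T$ and $R$ extends to an automorphism of $\nabla$. Parallel transport along any path is such an isomorphism, and its extension preserves all parallel tensors. Hence $H$ is transitive. The deck group $\Lambda$ lies in $H$, and $M=\Lambda\backslash H/K$.

Let $\widetilde\gamma$ be a lift of $\gamma\in D$. It preserves $\nabla$ and permutes the fields $s_X$. Since $d\gamma=c(\gamma)\rho(\gamma)$, it pulls the metric back to $\langle\rho(\gamma)\cdot,\rho(\gamma)\cdot\rangle$. The pulled back data have the same automorphism group $H$, so $\widetilde\gamma$ normalizes $H$. Choose $b\in H$ such that $b^{-1}\widetilde\gamma$ fixes the base point, and let $\varphi$ be conjugation by $b^{-1}\widetilde\gamma$. Then $\varphi(K)=K$ and $\widetilde\gamma(yK)=b\,\varphi(y)K$ for all $y\in H$.
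\end{proof}

\section{Global rigidity of Anosov actions}\label{sec:anosov}

An Anosov diffeomorphism of $M$ with a fully supported invariant measure is topologically transitive. By (S1), Theorem \ref{thm:anosov} is therefore a special case of the following.

\begin{theorem}\label{thm:anosovgen}
Let a countable Zariski dense subgroup $\Delta<G$ act on $M$ with a dense set of super-rigid points. Suppose that some element acts as a transitive Anosov diffeomorphism $f$. Then the action is $C^\infty$ conjugate to an affine action on an infranilmanifold.
\end{theorem}

\begin{proof}
By Proposition \ref{prop:alg}(4) and Theorem \ref{thm:smooth}, the bundles $E^s$ and $E^u$ are smooth, and $\Delta$ preserves a smooth connection $\nabla$. Benoist and Labourie \cite{BL} proved that a transitive Anosov diffeomorphism with smooth bundles and a smooth invariant connection is smoothly conjugate to an affine Anosov map of an infranilmanifold.

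So we may write $M=\Lambda\backslash N$, with $N$ simply connected nilpotent and $f$ affine. The subgroup $\Lambda_0=\Lambda\cap N$ is a lattice in $N$. It is characteristic in $\Lambda$, being its maximal normal nilpotent subgroup. It remains to show that every lift $\widetilde\gamma$ of every $\gamma\in\Delta$ normalizes the group $N$ of left translations.

Let $\nabla^0$ be the connection for which left invariant vector fields are parallel. In a left invariant frame $df$ is constant. Hence the coefficients of the invariant tensor $\nabla-\nabla^0$ span a finite dimensional $f$-invariant space of functions on $\Lambda_0\backslash N$. Since $f$ is mixing there for Haar measure, these coefficients are constant. Thus the Lie group $A=\Aut(N,\nabla)$ contains $N$, as well as all the lifts $\widetilde\gamma$.

A lift $\widetilde f$ normalizes $N$ and acts hyperbolically on $\mathfrak n$. If $Y\in\mathfrak n$ is stable or unstable, then $\ad Y$, acting on $\operatorname{Lie}(A)$, has conjugates tending to zero. So it is nilpotent. By Lie's theorem, all weights of $\mathfrak n$ on $\operatorname{Lie}(A)$ vanish. Thus $N$ is $\Ad$-unipotent in $A$.

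The same holds for $N'=\widetilde\gamma N\widetilde\gamma^{-1}$, which also contains $\Lambda_0$ as a lattice. Unipotent representations of $N'$ are polynomial, and $\Lambda_0$ is Zariski dense in $N'$. Since $\Ad(\Lambda_0)$ preserves $\mathfrak n$, so does $\Ad(N')$. Hence $N'\subset N\rtimes\Aut(N)$.

The linear part of $y\in N'$ has the same eigenvalues as $\Ad(y)|_{\mathfrak n}$. So the linear part is a unipotent representation of $N'$. It is trivial on $\Lambda_0$, and therefore trivial. Thus $N'=N$.
\end{proof}

\section{Other applications}\label{sec:other}

Call a locally free action of $G$ \emph{Anosov} if some regular element $g_0$ of a split Cartan subgroup is partially hyperbolic, with $E^c$ tangent to the orbits of its centralizer. The classification in \cite{DSVX} requires a dense set of such elements and excludes rank one factors.

\begin{coro}
An Anosov action of $G$ that satisfies Assumption \ref{A} for a smooth positive volume is $C^\infty$ conjugate to an affine action on some $\Lambda\backslash H/K$.
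\end{coro}

\begin{proof}
The subalgebra contracted by $\Ad(g_0)$ is tangent to $E^s$, and its conjugates span $\mathfrak g$. So the translates of $E^s$ span a bundle containing $E^c$. The same holds for $E^u$. Apply Proposition \ref{prop:alg}(4) and Theorem \ref{thm:wh}.
\end{proof}

\begin{coro}
Let $\Gamma$ be weakly irreducible. An action of $\Gamma$ with an Anosov element and a dense set of finite orbits is $C^\infty$ conjugate to an affine action on an infranilmanifold.
\end{coro}

\begin{proof}
Margulis' super-rigidity theorem, applied to the isotropy representations, shows that points with finite orbits are super-rigid. The Anosov element has dense periodic points, so it is transitive. Apply Theorem \ref{thm:anosovgen}.
\end{proof}

Finally, we show that Theorem \ref{thm:wh} needs an irreducibility hypothesis on the action.

\begin{eg}\label{eg}
Let $\Lambda<\mathrm{PSL}_2(\R)$ be a closed surface group with a Zariski dense Hitchin representation $\sigma:\Lambda\to\Sp(4,\Z)$; see \cite{LT}. Then $\mathrm{PSL}_2(\R)$ acts on
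\[
M=(\mathrm{PSL}_2(\R)\times\mathbb T^4)/\Lambda,
\]
preserving a volume, and the diagonal subgroup acts as an Anosov flow. Let $\Gamma=\SL_2(\Z[\sqrt{17}])$ act through one real embedding. Its image is dense and $\sigma$ is irreducible. So an element $g_0$ with hyperbolic image is weakly hyperbolic.

On the closed flow orbits in the zero section, the fiberwise exponents are proportional to Jordan projections of elements of $\sigma(\Lambda)$. These do not lie on a single ray \cite{Benoist}. An affine map of a double coset space with compact isotropy has the same exponents at every point. Hence this action is not smoothly conjugate to an affine action.
\end{eg}

\end{document}
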